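\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Phex}{\mathbf{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rem}{\mathrm{rem}}

\begin{document}

\title{On the Zero-Vorticity Lines of Vector Ambit Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the sign clusters of the mean circulation of self-similar, incompressible planar ambit fields. Simulations of 2-dimensional turbulence indicate that such clusters look like critical Bernoulli percolation. Suppose that the mean circulation around circles of radius $r$ has order $r^{-h}$, and that the driving L\'evy basis has a Gaussian component. We prove that for $h<3/4$ the clusters do not converge to the scaling limit of Bernoulli percolation. This includes the Kolmogorov--Kraichnan value $h=2/3$. For fractional Gaussian fields, whose correlations decay with exponent $a=2h$, it establishes non-universality in the whole range $a<3/2$ predicted by Weinrib in 1984. When the field is Gaussian and $a$ is below a universal constant, we also prove that the correlation length exponent has the predicted value $2/a$, and that no subsequential limit is conformally invariant.
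\end{abstract}

\section{Introduction}

Let $u$ be a smooth velocity field in the plane and $D_r(p)$ the disk with center $p$ and radius $r$. By Stokes' Theorem, the \textit{mean circulation}
\begin{equation}\label{meancirc}
\frac{1}{\pi r^2}\mathscr{C}_r(p;u):=\frac{1}{\pi r^2}\oint_{\partial D_r(p)}u(q)\cdot\dd q
\end{equation}
is the average of the vorticity over the disk. A rough field has no pointwise vorticity, and (\ref{meancirc}) takes its place at resolution $r$. With the modeling of 2-dimensional turbulence in view, Sauri \cite{Sauri} found the limits of (\ref{meancirc}) at fixed points, as $r\downarrow0$, for fields driven by a L\'evy basis. He also described a class of isotropic and incompressible models. The pointwise theory was continued in \cite{MS}.

One of the most striking observations about turbulent vorticity concerns the geometry of its sign. In the inverse cascade, velocity increments scale with exponent $1/3$, so that (\ref{meancirc}) has order $r^{-2/3}$; see \cite{BE}. Bernard, Boffetta, Celani and Falkovich \cite{BBCF} found numerically that the regions of positive vorticity look like critical percolation clusters, with $\mathrm{SLE}_6$ curves as boundaries. They also found that this feature disappears when the Fourier phases are randomized.

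Our goal is to decide whether linear ambit models can have this feature. We consider incompressible fields whose mean circulation at unit radius is
\begin{equation}\label{field}
f(p)=\int_{\R^2\times(0,\infty)}\kappa_t(p-q)\,L(\dd q\,\dd t),\qquad \kappa_t:=t^{-h}\,\rho*\varphi(\cdot/t).
\end{equation}
Here $L$ is a L\'evy basis, $\varphi$ is the profile of an eddy, $t$ is its size, and $\rho$ is the uniform density on the unit disk or another filter. The covariance of $f$ decays with exponent $a=2h$. By self-similarity, letting $r\downarrow0$ in (\ref{meancirc}) amounts to viewing $f$ at larger and larger scales.

The question is a case of an old problem in percolation. Extending the criterion of Harris \cite{Harris}, Weinrib and Halperin \cite{WH} and Weinrib \cite{Weinrib} predicted that planar percolation with correlations of exponent $a$ leaves the Bernoulli universality class when $a<3/2$. They also predicted that the correlation length exponent then becomes $2/a$. As noted in \cite{BBCF}, the turbulent value $a=4/3$ lies in this range.

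For planar Gaussian fields, box-crossing estimates and sharpness of the phase transition are known, also under slow decay of correlations \cite{BG,KST,MRV,Muirhead}. A heuristic derivation of the criterion is given in \cite{BMR}. The lower bound $2/a$ for the exponent is an inequality of the type found in \cite{CCFS}, and for strongly correlated planar Gaussian fields it appears in \cite{MSev}. Equality has been proved for the free field on certain metric graphs, where exact formulas are available \cite{DPR}. For planar fields such as (\ref{field}) we know of no earlier proof, for any $a$, of the matching upper bound, or of the statement that the critical scaling limit differs from the Bernoulli one. We prove the latter for all $a<3/2$, and the former for small $a$.

Several of our tools are borrowed. We glue arms as in Kesten \cite{Kesten}, and we encode crossings by a threshold level as in \cite{MRV}. The OSSS inequality was applied to a multiscale white noise by Muirhead \cite{Muirhead}, and to the exploration of level lines by Dewan and Muirhead \cite{DM}. The main new ingredients are Proposition \ref{insens}, by which an independent scaling limit must be insensitive to the large eddies, and a thinness bound for level lines that is uniform in $h$ (Lemma \ref{arms}).

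Section 2 fixes the notation and the assumptions. Section 3 states the results and gives examples. In Section 4 we construct the velocity fields behind (\ref{field}), and Section 5 contains the proofs. Appendix A states the results quoted from percolation theory, and Appendix B proves a technical lemma about Bernoulli percolation.

\section{Preliminaries and basic notation}

We write $\|p\|$ for the Euclidean norm and $|p|$ for the maximum norm. Positive constants $c,C$ may change from line to line.

\subsection{L\'evy bases and the vorticity field}

On $\HH:=\R^2\times(0,\infty)$ let $\mu(\dd q\,\dd t):=t^{-3}\dd q\,\dd t$. This measure is invariant under dilations of $\HH$ and rigid motions of $q$. Let $L$ be a L\'evy basis with control measure $\mu$ and seed $L'$. Thus $L$ is independently scattered and $\log\E e^{izL(B)}=\mu(B)\log\E e^{izL'}$; see \cite{RR}. We refer to $L$ as the \textit{noise}.

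\begin{assumption}\label{ass}
We have $0<h<1$. The functions $\varphi$ and $\rho$ are non-negative, radial, supported in the unit disk and have integral one. Moreover, $\varphi$ is smooth, and $\rho$ is bounded and radially non-increasing. The seed $L'$ is centered, has moments of all orders, and has a non-zero Gaussian component.
\end{assumption}

This assumption is in force throughout. After multiplying $L$ by a constant, we may write $L=W+J$, where $W$ is a standard white noise on $(\HH,\mu)$ and $J$ is an independent jump part. We call $L$ \textit{Gaussian} if $J=0$.

The field (\ref{field}) is stationary and isotropic. Its covariance is a constant multiple of $\rho*\rho*\|\cdot\|^{-2h}$. For a Borel set $B\subset\HH$, let $f^B$ be the integral (\ref{field}) restricted to $B$. The \textit{layers} of $f$ are $f_n:=f^{\HH_n}$, where
\[
\HH_0:=\R^2\times(0,1],\qquad \HH_n:=\R^2\times(2^{n-1},2^n],\quad n\ge1.
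\]
We write $f_{\le n}$ and $f_{>n}$ for the corresponding sums. The noise at $(q,t)$ affects the value at $p$ only if
\begin{equation}\label{range}
|p-q|\le1+t.
\end{equation}

\subsection{Geometrical preliminaries}

A \textit{quad} $Q$ is a closed Jordan domain with piecewise smooth boundary and two disjoint marked boundary arcs. Marking the two complementary arcs gives the conjugate quad $Q^*$. A \textit{crossing} of $Q$ is a path in $Q$ that joins the marked arcs. In a rectangle, the left and right sides are marked unless we say otherwise. For a continuous function $g$, define the \textit{threshold}
\[
T(g,Q):=\sup_{\gamma}\min_{p\in\gamma}g(p),
\]
where $\gamma$ runs over all crossings. The set $\{g>\ell\}$ contains a crossing of $Q$ if and only if $T(g,Q)>\ell$. The threshold is increasing in $g$ and commutes with the addition of constants. By planar duality,
\begin{equation}\label{dual}
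T(g,Q)=-T(-g,Q^*).
\end{equation}

\subsection{Bernoulli percolation}

Give the cells of a fixed hexagonal tiling independent fair signs, and let $\Phex$ be their law. A path is \textit{positive} if it lies in the interior of the union of the positive cells, and similarly for \textit{negative}.

\begin{definition}
The set $\{f>\ell\}$ is \textit{asymptotically Bernoulli} if, for all polygonal quads $Q_1,\dots,Q_m$,
\[
\P\big(T(f,RQ_j)>\ell\text{ for all }j\big)-\Phex\big(RQ_j\text{ has a positive crossing for all }j\big)\to0,\qquad R\to\infty.
\]
\end{definition}

By inclusion--exclusion, the joint laws of the crossing events then agree asymptotically. The property follows from convergence, in the quad-crossing topology of \cite{SS}, to the scaling limit of critical percolation. This is the limit whose interfaces are $\mathrm{SLE}_6$ loops \cite{Smirnov,CN}.

\section{Percolation Theorems for Ambit Fields}

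\subsection{Some intuitive description}

In a box of side $R$, the eddies of size $R$ act as a random shift of the level by about $R^{-h}$. A crossing probability therefore cannot react to a smaller shift. In Bernoulli percolation, however, the box contains about $R^{3/4}$ pivotal sites, and a shift of order $R^{-3/4}$ is already felt. These two statements conflict when $h<3/4$.

The difficulty is that a scaling limit does not describe pivotal sites. They are microscopic, and they are rare events whose probability could be distorted by the long-range correlations. We first show that, if the limit were Bernoulli, crossings at scale $r$ could be found with a safety margin much larger than $r^{-h}$. Such crossings survive the removal of the long-range part of the field. They can then be glued through all scales, which recovers the count of pivotal sites.

For small $h$ we argue in the opposite direction. Level lines are thin, with an exponent that does not degenerate as $h\downarrow0$. An exploration of these lines therefore meets few of the small eddies, and this forces the large eddies to determine the width of the critical window.

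\subsection{The main theorems}

\begin{theorem}[\textbf{Non-Bernoulli limit}]\label{main}
Let $h<3/4$. Then there is no level $\ell\in\R$ for which $\{f>\ell\}$ is asymptotically Bernoulli.
\end{theorem}

For Gaussian $L$, the set $\{f>0\}$ crosses every square with probability $1/2$. Given $0<\varepsilon<1/2$, define the \textit{correlation length}
\[
\xi_\varepsilon(\ell):=\inf\big\{R\ge1:\ \P\big(T(f,[0,R]^2)>\ell\big)\le\varepsilon\big\},\qquad\ell>0.
\]

\begin{theorem}[\textbf{The Weinrib--Halperin exponent}]\label{exponent}
There is a universal constant $h_0\in(0,1/2]$ such that the following holds for Gaussian $L$ and $h<h_0$. For every rectangle $Q$, the random variables $R^hT(f,RQ)$, $R\ge1$, are tight and have uniformly bounded densities. For every $0<\varepsilon<1/2$ there are $c,C>0$ such that, with $a=2h$,
\[
c\,\ell^{-2/a}\le\xi_\varepsilon(\ell)\le C\,\ell^{-2/a},\qquad0<\ell\le1.
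\]
\end{theorem}

\begin{theorem}[\textbf{Loss of conformal invariance}]\label{conformal}
Let $L$ be Gaussian and $h<h_0$.
\begin{description}
\item[i)] There are two conformally equivalent quads $Q$ and $Q'$ such that
\[
\inf_{R\ge1}\Big\{\P\big(T(f,RQ)>0\big)-\P\big(T(f,RQ')>0\big)\Big\}>0.
\]
\item[ii)] There is no sequence $R_n\to\infty$ along which, for every pair $Q_1,Q_2$ of disjoint translates of the unit square, the events $\{T(f,R_nQ_1)>0\}$ and $\{T(f,R_nQ_2)>0\}$ become uncorrelated.
\end{description}
\end{theorem}

\begin{remark}
None of these theorems assumes that a scaling limit exists. Theorem \ref{conformal} i) shows that, for $h<h_0$, Cardy's formula fails along every subsequence, as does any other formula depending only on the conformal modulus.
\end{remark}

\subsection{Examples}

\subsubsection*{Fractional Gaussian fields}
For Gaussian $L$, the field $f$ is the fractional Gaussian field with covariance $\|p\|^{-a}$, convolved with $\rho$. Up to a constant factor its law does not depend on $\varphi$. It is smooth if $\rho$ is smooth. Theorem \ref{main} applies for all $a<3/2$.

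\subsubsection*{Kolmogorov--Kraichnan scaling}
The value $h=2/3$ gives the $k^{-5/3}$ energy spectrum. The Gaussian case is the idealized form of the phase-randomized field of \cite{BBCF}. Theorem \ref{main} shows that it is not in the percolation class, and that adding independent Poissonian eddies through $J$ does not change this.

\subsubsection*{A non-linear field}
The decay of the covariance alone is no obstruction. Let $f$ be Gaussian. Let $s(p)=\pm1$ be an independent hexagonal coloring, placed in the plane by a uniform random rigid motion. The stationary isotropic field $s+\frac12\tanh f$ has a covariance asymptotic to a multiple of $\|p\|^{-2h}$, by the Hermite expansion of $\tanh$. Its sign clusters are those of $s$.

\section{A class of incompressible and self-similar ambit fields}

We now construct a velocity field whose mean circulation is (\ref{field}). Write $q^\perp=(-q_2,q_1)$, regard $\varphi$ as a function of the radius, and put
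\[
F(q):=\frac{q^\perp}{\|q\|^2}\int_0^{\|q\|}s\varphi(s)\,\dd s.
\]
This is one of the isotropic divergence-free kernels of \cite[Section 4]{Sauri}, and its curl is $\varphi$. The ambit sets in \cite{Sauri} are compact. To obtain exact scaling we instead superpose all sizes:
\[
X(p):=\int_\HH t^{1-h}\Big[F\Big(\frac{p-q}{t}\Big)-F\Big(\frac{-q}{t}\Big)\Big]L(\dd q\,\dd t).
\]
Line integrals of $X$ are understood as integrals with values in $L^2(\P)$.

\begin{proposition}\label{velocity}
The field $X$ is well defined, has homogeneous and isotropic increments, and is self-similar with index $1-h$. Its flux through every circle vanishes. If $\rho$ is the uniform density on the unit disk, then for every $r>0$
\[
\Big(\frac{1}{\pi r^2}\mathscr C_r(p;X)\Big)_{p\in\R^2}\overset{d}{=}\big(r^{-h}f(p/r)\big)_{p\in\R^2}.
\]
\end{proposition}

\begin{proof}
We have $\|F(q)\|\le C(1+\|q\|)^{-1}$ and $\|\nabla F(q)\|\le C(1+\|q\|)^{-2}$. Hence $\|F(\cdot+z)-F\|_{L^2}^2\le C\log(1+\|z\|^2)$, and
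\[
\E\|X(p)-X(p')\|^2\le C\int_0^\infty t^{1-2h}\log\big(1+\|p-p'\|^2t^{-2}\big)\,\dd t=C\|p-p'\|^{2-2h}.
\]
The symmetries follow from those of $\mu$ and $F$. Integration against $L$ is a bounded linear map from $L^2(\mu)$ to $L^2(\P)$, so it commutes with line integrals. Applying the divergence theorem and Stokes' Theorem to the kernel gives zero flux and $\mathscr C_1(p;X)=\pi f(p)$. Self-similarity gives the general radius.
\end{proof}

\begin{corollary}
If $h<3/4$, and in particular if $X$ has the Kolmogorov index $1/3$, then the sets $\{p:\mathscr C_r(p;X)>0\}$ do not converge to the scaling limit of critical percolation as $r\downarrow0$.
\end{corollary}

\section{Proofs}

We first collect the basic properties of the layers. We then show that asymptotic independence of crossings forces insensitivity to the level, and deduce Theorem \ref{main}. The proofs of Theorems \ref{exponent} and \ref{conformal} follow.

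\subsection{Preliminary results and remarks}

\begin{lemma}\label{layers}
Every $f^B$ has a continuous version. For $A\ge1$, $n\ge0$ and $B\subset\HH_n$,
\[
\E\sup_{|p|\le A2^n}|f^B(p)|\le C_A2^{-hn}.
\]
If $n\ge1$, then also $\E\sup_{|p|\le A2^n}\|\nabla f^B(p)\|\le C_A2^{-(1+h)n}$, and both constants can be taken independent of $h$ and $\rho$.
\end{lemma}

\begin{proof}
For every multi-index $\alpha$ we have $\|\partial^\alpha\kappa_t\|_{L^2}\le C_\alpha t^{1-h-|\alpha|}$. For $n\ge1$ this gives $\E|\partial^\alpha f^B(p)|^2\le C2^{-2(h+|\alpha|)n}$. Both bounds follow from the Sobolev embedding on the rescaled square.

For $t\le1$ and $\|z\|\le1$,
\[
\|\kappa_t(\cdot+z)-\kappa_t\|_\infty\le C\|z\|,\qquad\|\kappa_t(\cdot+z)-\kappa_t\|^2_{L^2}\le Ct^{4-2h}\|z\|.
\]
So for $B\subset\HH_0$ and $m\ge2$, the $m$-th cumulant of $f^B(p+z)-f^B(p)$ is $O(\|z\|^{m-1})$. The sixth moment is then $O(\|z\|^3)$, and Kolmogorov's criterion applies. For general $B$, the sum over the layers converges locally uniformly by the bounds just proved.
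\end{proof}

\begin{lemma}\label{fkg}
Let $B^+,B^-,B_1,\dots,B_m$ be disjoint. Let $E_j$ be an event determined by $(f^{B^+},f^{B^-},f^{B_j})$ which is increasing in the first field and decreasing in the second. Then $\P(\bigcap_jE_j)\ge\prod_j\P(E_j)$.
\end{lemma}

\begin{proof}
Approximate the non-negative kernel by non-negative simple functions, and interpolate the fields linearly on a fine grid. This shows that $(f^{B^+},-f^{B^-})$ is a limit in law of increasing functions of finitely many independent variables. It is therefore positively associated \cite{EPW}. Given this pair, the events $E_j$ are independent, and their conditional probabilities are increasing functions of it.
\end{proof}

We use the Gaussian component of $L$ as follows. For $0<\mu(B)<\infty$ put
\[
Z_B:=\mu(B)^{-1/2}W(B),\qquad g_B(p):=\mu(B)^{-1/2}\int_B\kappa_t(p-q)\,\mu(\dd q\,\dd t).
\]
Then $Z_B$ is standard normal, and it is independent of $f^{B'}-Z_Bg_B$ whenever $B\subset B'$. If $B=\{|q|\le A\}\times(t_0,t_1]$, then
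\begin{equation}\label{bump}
0\le g_B(p)\le\mu(B)^{-1/2}\int_{t_0}^{t_1}t^{-1-h}\,\dd t,\qquad\text{with equality on the right if }|p|\le A-1-t_1.
\end{equation}
For $R\ge1$, the choice $A=4R$, $t_0=R$, $t_1=2R$ gives
\begin{equation}\label{shift}
f=f'+\sigma R^{-h}Z\qquad\text{on }[-R,R]^2,
\end{equation}
where $Z$ is standard normal and independent of $f'$, and $\sigma>0$ does not depend on $R$. Consequently, if $Q\subset[-A,A]^2$ with $A\ge1$, then
\begin{equation}\label{density}
R^hT(f,RQ)=Y+\sigma A^{-h}Z
\end{equation}
with $Y$ independent of $Z$. In particular, $T(f,RQ)$ has a density bounded by $C_QR^h$.

Let $S$ be a bounded function of a standard normal variable $Z$ and of independent data. Let $S^{(s)}$ be obtained by replacing $Z$ with $Z+s$, and use the same notation for events. Since $\E S^{(s)}=\E[Se^{sZ-s^2/2}]$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{cm}
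\big|\E S^{(s)}-\E S\big|^2\le(e^{s^2}-1)\operatorname{Var}S,\qquad\P(E)\ge e^{-s^2}\,\P(E^{(s)})^2.
\end{equation}

\subsection{Independence implies insensitivity}

\begin{proposition}\label{insens}
Fix a quad $Q$, a level $\ell$ and a sequence $R_n\to\infty$. Suppose that, for every pair $Q_1,Q_2$ of disjoint translates of $Q$, the covariance of the events $\{T(f,R_nQ_1)>\ell\}$ and $\{T(f,R_nQ_2)>\ell\}$ tends to zero. Then for every $M>0$
\[
\P\big(|T(f,R_nQ)-\ell|\le MR_n^{-h}\big)\to0.
\]
\end{proposition}

\begin{proof}
Let $Q\subset[-A,A]^2$ with $A\ge1$, and put $\tau_n:=R_n^h(T(f,R_nQ)-\ell)$. Fix $m\ge1$ and place $m^2$ disjoint translates $Q_j$ of $Q$ in $[-3mA,3mA]^2$. Let $S$ be the number of $j$ with $T(f,R_nQ_j)>\ell$. By hypothesis, $\operatorname{Var}S\le m^2$ for large $n$.

Apply (\ref{shift}) with $3mAR_n$ in place of $R$. Adding one to $Z$ raises $f$ by $s_mR_n^{-h}$ on all the quads $R_nQ_j$, where $s_m:=\sigma(3mA)^{-h}$. By stationarity and (\ref{cm}), for large $n$,
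\begin{equation}\label{small}
\P(-s_m<\tau_n\le0)=m^{-2}\big(\E S^{(1)}-\E S\big)\le2/m.
\end{equation}

Suppose that $\P(|\tau_n|\le M)\ge\delta>0$ along a subsequence. By (\ref{density}), $\tau_n=Y_n+\sigma A^{-h}Z$ with $Y_n$ independent of $Z$. Along the subsequence we then have $\P(|Y_n|\le M')\ge\delta/2$ for some fixed $M'$. So the density of $\tau_n$ is bounded below on $[-\sigma,0]$, uniformly along the subsequence. The left-hand side of (\ref{small}) is therefore at least $cm^{-h}$, with $c$ independent of $m$. Since $h<1$, this is impossible for large $m$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\Theta$ be the rotation by $\pi/2$. For an integer $K\ge16$ and $k\in\{0,1,2,3\}$, put $\mathcal A:=\{8\le|p|\le K\}$ and
\[
U_k:=\mathcal A\cup\Theta^k\big([3,8]\times[-\tfrac14,\tfrac14]\big)\cup\Theta^k\big([K,6K]\times[-\tfrac K4,\tfrac K4]\big).
\]
Thus $U_k$ is an annulus with an inner and an outer corridor attached. Its \textit{ends} are the sides of these corridors at $|p|=3$ and $|p|=6K$. The following lemma is proved in Appendix B.

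\begin{lemma}\label{quads}
Let $\varepsilon>0$ and let $K$ be large enough. There are finite families $\mathcal Q_k$ of polygonal quads contained in $U_k$, whose marked arcs are the ends of $U_k$, such that
\[
\liminf_{r\to\infty}\Phex\big(\text{for each }k,\text{ some }rQ\text{ with }Q\in\mathcal Q_k\text{ has a crossing of sign }(-1)^k\big)\ge K^{-5/4-\varepsilon}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
We assume that $\{f>\ell\}$ is asymptotically Bernoulli and show that $h\ge3/4$. Fix $0<\varepsilon<1/2$. Take $K$ as in Lemma \ref{quads}, with $K^\varepsilon\ge40$.

\medskip\noindent\textbf{Crossings with a margin.}
Call a path \textit{$(k,m)$-good} for a function $g$ if $(-1)^k(g-\ell)>m$ on it. We define two events.
\begin{itemize}
\item $E(g,r,m)$: for each $k$, some $rQ$ with $Q\in\mathcal Q_k$ has a $(k,m)$-good crossing.
\item $G(g,r,m)$: for each $k$, a $(k,m)$-good path crosses the rectangle $r\Theta^k([3,6]\times[-\frac14,\frac14])$ in the short direction.
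\end{itemize}
Under $\Phex$, the four short crossings are independent for large $r$, and each has limiting probability at least $1/2$ by \cite{Smirnov}. A negative crossing of $Q$ excludes a positive crossing of $Q^*$. For $f$, the absence of a crossing of $Q^*$ in $\{f>\ell\}$ gives almost surely a crossing of $Q$ in $\{f<\ell\}$, by (\ref{dual}) and (\ref{density}). Our hypothesis therefore transfers the lower bounds for both events to $f$, with $m=0$.

The hypothesis also makes crossings of disjoint polygonal quads asymptotically uncorrelated. So Proposition \ref{insens} applies to each of the finitely many quads involved and to their conjugates. Hence, for every $M'>0$,
\begin{equation}\label{margin}
\liminf_{r\to\infty}\P\big(E(f,r,M'r^{-h})\big)\ge K^{-5/4-\varepsilon},\qquad
\liminf_{r\to\infty}\P\big(G(f,r,M'r^{-h})\big)\ge\frac1{16}.
\end{equation}

\medskip\noindent\textbf{Removing the long-range part.}
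Put $\Lambda:=\{(q,t):t\le|q|/100\}$. The fields $f^\loc:=f^\Lambda$ and $f^\rem:=f^{\HH\setminus\Lambda}$ are independent. By (\ref{range}), the field $f^{\HH_n\setminus\Lambda}$ vanishes outside $\{|p|\le102\cdot2^n\}$. The variables
\[
\chi_n:=2^{hn}\sup_{p}|f^{\HH_n\setminus\Lambda}(p)|
\]
are independent, and $\E\chi_n\le C$ by Lemma \ref{layers}. For $r\ge1$ let
\[
V(r):=\sum_{n:\,102\cdot2^n\ge r}2^{-hn}\chi_n.
\]
Then $\E V(r)\le Cr^{-h}$. Moreover, $|f^\rem(p)|\le V(r)$ for $|p|\ge r$, and $|f^\rem|\le V(1)$ everywhere.

For $R\ge2$ and $n_*:=\lceil\log_2R\rceil$, consider the event
\[
\Gamma_R:=\big\{\chi_n\le M\text{ for all }n\le n_*\big\}\cap\Big\{\sum_{n>n_*}2^{-hn}\chi_n\le MR^{-h}\Big\}.
\]
On $\Gamma_R$ we have $V(r)\le m(r):=C_1Mr^{-h}$ for $1\le r\le R$, where $C_1\ge1$ depends only on $h$. By independence and Markov's inequality, $\P(\Gamma_R)\ge(1-C/M)^{n_*+2}$ and $\P(V(r)>m(r))\le C/M$. Fix $M$ so large that
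\[
\P(\Gamma_R)\ge cR^{-\varepsilon}\qquad\text{and}\qquad\P\big(V(r)>m(r)\big)\le K^{-2}/4.
\]
Now use (\ref{margin}) with $M'=2C_1M$. We obtain $r_0\ge100$ such that, for all $r\ge r_0$,
\begin{equation}\label{onestep}
\P\big(E(f^\loc,r,m(r))\big)\ge\tfrac12K^{-5/4-\varepsilon},\qquad\P\big(G(f^\loc,r,m(r))\big)\ge\tfrac1{20}.
\end{equation}

\medskip\noindent\textbf{Gluing the scales.}
Let $r_j:=r_0K^j$, fix $N\ge1$, and put $R:=3r_N$. Constants below do not depend on $N$. Define
\[
E_j:=E(f^\loc,r_j,m(r_j))\quad(0\le j<N),\qquad G_j:=G(f^\loc,r_j,m(r_j))\quad(1\le j<N).
\]
Let $\Sigma:=[-6r_0,6r_0]\times[-r_0/4,r_0/4]$. Let $H$ be the event that $f^\loc>-M_0$ on $\Sigma$ and $f^\loc<M_0$ on $\Theta\Sigma$, where $M_0$ is chosen so that $\P(H)\ge1/2$.

We check that Lemma \ref{fkg} applies to these events. Noise at $(q,t)\in\Lambda$ with $|q|\ge100$ affects only points with $|p-q|\le|q|/50$. Therefore:
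\begin{itemize}
\item noise with $|q|<2r_0$ affects only $H$;
\item noise with $7r_j<|q|<2r_{j+1}$ affects only $E_j$;
\item noise with $2r_j\le|q|\le7r_j$ affects only points with $1.8r_j\le|p|\le7.2r_j$.
\end{itemize}
In the last region, all our sets lie within distance $r_j/4$ of the axes. Those near the horizontal axis carry lower bounds on $f^\loc$, and those near the vertical axis carry upper bounds. Let $B^+$ consist of the points of $\Lambda$ of the third kind with $|q_1|\ge|q_2|$, and let $B^-$ consist of the other points of the third kind. Then $f^{B^+}$ vanishes on every set that carries an upper bound, and $f^{B^-}$ vanishes on every set that carries a lower bound. So all the events are increasing in $f^{B^+}$ and decreasing in $f^{B^-}$, and otherwise depend on disjoint parts of the noise.

The event $\Gamma_R$ is independent of $f^\loc$. By Lemma \ref{fkg} and (\ref{onestep}), the event
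\[
\Xi:=\Gamma_R\cap H\cap\bigcap_jE_j\cap\bigcap_jG_j
\]
satisfies
\begin{equation}\label{fourarm}
\P(\Xi)\ge cR^{-\varepsilon}\big(K^{-5/4-\varepsilon}/40\big)^N\ge cR^{-5/4-3\varepsilon}.
\end{equation}

On $\Xi$ the margins absorb $f^\rem$, so all the paths are $(k,0)$-good for $f$. For each $k$, the paths given by $E_{j-1}$ and $E_j$ both run through the $k$-th rectangle of $G_j$ lengthwise. The path given by $G_j$ joins them. We obtain two paths in $\{f>\ell\}$ from $\Sigma$ to the outer ends of the last horizontal corridors, and two paths in $\{f<\ell\}$ from $\Theta\Sigma$ to the outer ends of the last vertical corridors. Outside the last corridors, these paths stay in $\{|p|\le r_N\}$. Finally, $f>-M_0-C_1M$ on $\Sigma$ and $f<M_0+C_1M$ on $\Theta\Sigma$.

\medskip\noindent\textbf{Counting pivotal boxes.}
Let $Q_R:=[-R,R]^2$, and let $\mathrm{Cr}$ be the event $\{T(f,Q_R)>\ell\}$. Let $I$ be the set of $x\in30r_0\mathbb Z^2$ with $|x|\le r_N$, so that $\#I\ge cR^2$. For $x\in I$, let $Z_x$ and $g_x$ be the variable and the function attached to the set $\{|q-x|\le10r_0\}\times(\frac12,1]$. The $Z_x$ are independent. By (\ref{range}) and (\ref{bump}), the $g_x$ have disjoint supports and take values in $[0,\gamma]$. They equal $\gamma>0$ on $\{|p-x|\le6r_0\}$, where $\gamma$ does not depend on $x$ or $N$.

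Given $f-Z_xg_x$, the event $\mathrm{Cr}$ has the form $\{Z_x>\theta_x\}$ for some $\theta_x\in[-\infty,\infty]$. Hence $\E[\mathbf 1_{\mathrm{Cr}}Z_x]=\E\,\Phi'(\theta_x)$, where $\Phi$ is the standard normal distribution function. Adding $s>0$ to every $Z_x$ raises $f$ by at most $s\gamma$. By (\ref{density}), this raises $\P(\mathrm{Cr})$ by at most $CsR^h$. Differentiating at $s=0$ gives
\begin{equation}\label{russo}
\sum_{x\in I}\E\,\Phi'(\theta_x)=\sum_{x\in I}\E[\mathbf 1_{\mathrm{Cr}}Z_x]\le CR^h.
\end{equation}

Let $\Xi_x$ be the translate of $\Xi$ by $x$, and put $s_0:=(M_0+C_1M+|\ell|)/\gamma$. On $\Xi_x$, the function $f+s_0g_x$ exceeds $\ell$ on $x+\Sigma$ and on the two positive paths. These paths leave $Q_R$ through its left and right sides, so $T(f+s_0g_x,Q_R)>\ell$. In the same way, $\{f-s_0g_x<\ell\}$ contains a path from the top to the bottom of $Q_R$. Thus $|Z_x-\theta_x|\le s_0$ on $\Xi_x$.

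We have $\Phi(\theta+s_0)-\Phi(\theta-s_0)\le C\,\Phi'(\theta)^{1-\varepsilon}$ for all $\theta$. By Jensen's inequality,
\[
\P(\Xi)=\P(\Xi_x)\le C\big(\E\,\Phi'(\theta_x)\big)^{1-\varepsilon}.
\]
Combining this with (\ref{fourarm}) and (\ref{russo}), and letting $N\to\infty$, we get
\[
2-\frac{5/4+3\varepsilon}{1-\varepsilon}\le h.
\]
Since $\varepsilon$ was arbitrary, $h\ge3/4$.
\end{proof}

\subsection{Proof of Theorem \ref{exponent}}

From now on $L$ is Gaussian. Since $\varphi$ then affects the law of $f$ only through a constant factor, we fix it once and for all. A constant is called \textit{universal} if it does not depend on $h$ or $\rho$.

\begin{lemma}\label{rsw}
Let $g$ be $f$ or one of the fields $f_{\le n}$. Then $\{g>0\}$ crosses any square with probability $1/2$. For each integer $k\ge1$ there is a universal $c_k>0$ such that $\{g>0\}$ crosses any $kr\times r$ rectangle in the long direction with probability at least $c_k$.
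\end{lemma}

\begin{proof}
The threshold of a square has a symmetric law, by (\ref{dual}), isotropy and the symmetry $g\overset{d}{=}-g$. It has no atoms, by (\ref{bump}) with $(t_0,t_1]=(\frac12,1]$ and $A$ large. This proves the first claim.

Declare an edge of a fine square grid open if $g>0$ on all of it. This bond process has the symmetries of the grid, and it is positively associated by Lemma \ref{fkg}. As the mesh tends to zero, the probability that it crosses a square tends to $1/2$. The second claim follows from Theorem \ref{KST}.
\end{proof}

By gluing four rectangles, $\{g>0\}$ contains a circuit around the origin in $\{r\le|p|\le2r\}$ with probability at least $c_4^4$.

\begin{lemma}\label{arms}
Let $1\le u\le v$.
\begin{description}
\item[i)] There are universal constants $\eta\in(0,1/2]$ and $C$ such that, for every $\ell$, a connected subset of $\{f=\ell\}$ joins $\{|p|\le u\}$ to $\{|p|\ge v\}$ with probability at most $C(u/v)^\eta$.
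\item[ii)] The same bound holds for $\{f>0\}$ in place of $\{f=\ell\}$, with constants that depend on $h$.
\end{description}
\end{lemma}

\begin{proof}
Choose $r_j=2^{n_j}$ for $1\le j\le\bar\jmath$, with $n_{j+1}=n_j-3$, $2r_1\le v$ and $r_{\bar\jmath}\ge\max(u,16)$. We may assume that $v/u$ is large and take $\bar\jmath\ge\frac13\log_2(v/u)-C$. Let $A_j:=\{r_j\le|p|\le2r_j\}$. On $A_j$, the field $f_{\le n_j-3}$ depends only on the noise in
\[
N_j:=\{(q,t):\ t\le r_j/8,\ \ 3r_j/4\le|q|\le9r_j/4\}.
\]
These sets are disjoint. Let $\mathcal F_j$ be generated by the noise outside $\bigcup_{i\ge j}N_i$. Then $w_j:=f_{>n_j-3}$ is $\mathcal F_j$-measurable, and the restriction of $f$ to $A_j$ is $\mathcal F_{j+1}$-measurable. Put
\[
O_j:=r_j^h\sup_{A_j}|w_j-w_j(0)|.
\]

\medskip\noindent\textbf{Most oscillations are bounded.}
For $i\ge1$ let
\[
\zeta_i:=\sup_{|p|\le2^{i+3}}\big(2^{hi}|f_i(p)|+2^{(1+h)i}\|\nabla f_i(p)\|\big).
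\]
These variables are independent. By Lemma \ref{layers} and Gaussian concentration, $\E e^{\zeta_i}$ is bounded by a universal constant. The mean value theorem gives $O_j\le12\sum_{i\ge n_j-2}2^{-(i-n_j)}\zeta_i$. Hence $\sum_jO_j\le\sum_i\omega_i\zeta_i$, with deterministic weights $0\le\omega_i\le96$ whose sum is at most $96\bar\jmath$. By Jensen's inequality, $\E\exp(\sum_jO_j/96)\le e^{C\bar\jmath}$. So there is a universal $M$ such that
\begin{equation}\label{osc}
\P\big(O_j>M\text{ for at least }\bar\jmath/2\text{ indices }j\big)\le e^{-\bar\jmath}.
\end{equation}

\medskip\noindent\textbf{A circuit of one sign.}
Let $i=n_j-3$, so that $A_j\subset\{|p|\le16\cdot2^i\}$. By Lemma \ref{layers}, $f_i>-M_12^{-hi}$ on $A_j$ with probability at least $1/2$, for a universal $M_1$. Apply (\ref{bump}) to $\{|q|\le18\cdot2^i\}\times(2^{i-1},2^i]$. The resulting function is constant on $A_j$, where it is at least a universal multiple of $2^{-hi}$. By (\ref{cm}), $f_i>Mr_j^{-h}$ on $A_j$ with a universal positive probability. Independently, $\{f_{\le i-1}>0\}$ contains a circuit in $A_j$ with probability at least $c_4^4$. Both events are independent of $\mathcal F_j$.

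If they occur, and if $O_j\le M$ and $w_j(0)\ge\ell$, then $f>\ell$ on the circuit. If $w_j(0)<\ell$, we use the opposite signs and get a circuit on which $f<\ell$. Either circuit blocks $\{f=\ell\}$.

Let $I_j$ be the indicator that $A_j$ contains no circuit of either kind. We have shown that $\E[I_j\,|\,\mathcal F_j]\le1-c$ on $\{O_j\le M\}$, with $c$ universal. Successive conditioning gives
\[
\E\prod_jI_j\,(1-c)^{-\mathbf 1\{O_j\le M\}}\le1.
\]
Together with (\ref{osc}), this yields $\P(I_j=1\text{ for all }j)\le e^{-\bar\jmath}+(1-c)^{\bar\jmath/2}$, which proves i).

For ii), replace $O_j$ by $r_j^h\sup_{A_j}|w_j|$, which is at most $\sum_{i\ge n_j-2}2^{-h(i-n_j)}\zeta_i$. Then (\ref{osc}) holds with $M$ depending on $h$. The rest of the argument is the same, except that we always use the circuit on which $f<0$.
\end{proof}

We set $h_0:=\eta$. The next lemma uses the interpolation of Maurey and Pisier \cite{Pisier}.

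\begin{lemma}\label{resample}
Let $Q$ be a rectangle and let $B_1,\dots,B_m\subset\HH$. Let $f^{(i)}$ be obtained from $f$ by resampling the noise in $B_i$. Then
\[
\sum_i\E\big|T(f,Q)-T(f^{(i)},Q)\big|\le\frac\pi2\,\sup_{p}\sum_i\E|f^{B_i}(p)|.
\]
\end{lemma}

\begin{proof}
Define $\hat T$ as $T$, but using the paths of a finite grid in $Q$ and only the values at its vertices. Then $\hat T(g)=g(v(g))$, where $v(g)$ is the first vertex, in a fixed order, at which $g$ takes this value. Let $\tilde f^{B_i}$ be the resampled copy of $f^{B_i}$, and put
\[
f_s:=f-f^{B_i}+f^{B_i}\cos s+\tilde f^{B_i}\sin s,\qquad0\le s\le\pi/2.
\]
For each $s$, the fields $f_s$ and $\partial_sf_s$ are independent, with the laws of $f$ and $f^{B_i}$.

The function $s\mapsto\hat T(f_s)$ is Lipschitz. Two Lipschitz functions have the same derivative almost everywhere on the set where they agree. So the derivative of $\hat T(f_s)$ is $(\partial_sf_s)(v(f_s))$ for almost every $s$, and
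\[
\E|\hat T(f)-\hat T(f^{(i)})|\le\frac\pi2\sum_v\P(v(f)=v)\,\E|f^{B_i}(v)|.
\]
Sum over $i$, let the mesh tend to zero, and apply Fatou's lemma.
\end{proof}

\begin{proposition}\label{gap}
Let $h<h_0$, $R\ge16$ and $Q=[0,kR]\times[0,R]$, with $k\ge1$ an integer. Put $T^+:=T(f,Q)$ and $T^-:=T(f,Q^*)$. Then $\E(T^--T^+)_+\le C_kR^{-h}$.
\end{proposition}

\begin{proof}
Let $\mathcal N_\ell$ be the event that a connected subset of $\{f=\ell\}\cap Q$ joins the top and the bottom of $Q$. It occurs exactly when neither $\{f>\ell\}$ nor $\{f<\ell\}$ crosses $Q$ from left to right. By (\ref{dual}), $\mathcal N_\ell=\{T^+\le\ell\le T^-\}$. Lemma \ref{rsw} gives $\P(\mathcal N_\ell)\le1-c_k$ for every $\ell$. Hence
\begin{equation}\label{var}
\E(T^--T^+)_+=\int_\R\P(\mathcal N_\ell)\,\dd\ell\le c_k^{-1}\int_\R\operatorname{Var}(\mathbf 1_{\mathcal N_\ell})\,\dd\ell.
\end{equation}

Let $2^{\bar n}\le R<2^{\bar n+1}$. For $n\le\bar n$, cut $\HH_n$ into \textit{blocks} lying above the squares of the grid $2^n\mathbb Z^2$. Finitely many of them affect $Q$. Treat $\bigcup_{n>\bar n}\HH_n$ as one further block. We apply Theorem \ref{OSSS} to the independent noises in these blocks.

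\medskip\noindent\textbf{The exploration.}
To \textit{open} a closed unit cell means to query all blocks that affect $f$ on its intersection with $Q$. Choose a horizontal line at a uniform height in $[0,R]$, and open all cells that meet it inside $Q$. At each later step, consider the part of $\{f=\ell\}\cap Q$ that lies in the opened cells, and take its components that meet the line. Open a new cell that meets one of them, and stop when there is none. At that point every component of $\{f=\ell\}\cap Q$ that meets the line is known. So $\mathcal N_\ell$ is determined.

Consider a block of $\HH_n$ above a square with center $z$, at distance $d$ from the line. If it is queried and $d>4\cdot2^n$, then a connected subset of $\{f=\ell\}$ joins $\{|p-z|\le4\cdot2^n\}$ to the line. By Lemma \ref{arms} i), the block is queried with probability at most $C(2^n/d)^\eta$. Averaging over the line gives the bound $C(2^n/R)^\eta$, uniformly in $\ell$.

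\medskip\noindent\textbf{The influences.}
Resampling a block can change $\mathbf 1_{\mathcal N_\ell}$ only if $\ell$ lies between the old and new values of $T^+$, or between those of $T^-$. So the integral over $\ell$ of the influence of the block is at most the sum of the expected absolute changes of $T^+$ and $T^-$.

A point is affected by a bounded number of blocks in each layer. By Lemmas \ref{layers} and \ref{resample}, the integrated influences of the blocks of $\HH_n$ add up to at most $C2^{-hn}$. The last block contributes at most $CR^{-h}$. Theorem \ref{OSSS} now gives
\[
\int_\R\operatorname{Var}(\mathbf 1_{\mathcal N_\ell})\,\dd\ell\le C\sum_{n\le\bar n}(2^n/R)^\eta\,2^{-hn}+CR^{-h}\le CR^{-h},
\]
where the last step uses $h<\eta$. We conclude by (\ref{var}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{exponent}]
Keep the notation of Proposition \ref{gap}, with $k$ even. The rectangle $Q$ contains $k/2$ squares of side $R$ at mutual distance at least $R$. The restrictions of $f_{\le\bar n-3}$ to these squares are independent. So, with probability $1-2^{-k/2}$, the set $\{f_{\le\bar n-3}>0\}$ crosses one of them vertically. In that case $T^->-\sup_Q|f_{>\bar n-3}|$. By Lemma \ref{layers}, this supremum has mean at most $C_kR^{-h}$. Proposition \ref{gap} and Markov's inequality give
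\[
\P(T^+<-\lambda R^{-h})\le2^{-k/2}+C_k/\lambda,\qquad\lambda>0.
\]

A crossing of a long rectangle contains a crossing of each shorter rectangle of the same width. Choosing first $k$ and then $\lambda$ large, we see that the lower tails of $R^hT(f,RQ_0)$ are uniformly small for every fixed rectangle $Q_0$. Bounded values of $R$ cause no difficulty, since $f$ is continuous. The upper tails follow from (\ref{dual}) and the symmetry of $f$. The bound on the densities is (\ref{density}).

Write $T_R:=T(f,[0,R]^2)$. If $\P(T_R>\ell)\le\varepsilon$, then $\frac12-\varepsilon\le\P(0<T_R\le\ell)\le C\ell R^h$. This gives the lower bound on $\xi_\varepsilon$. By tightness there is $\lambda\ge1$ with $\P(T_R>\lambda R^{-h})\le\varepsilon$ for all $R\ge1$. Taking $R=(\lambda/\ell)^{1/h}$ gives the upper bound.
\end{proof}

\subsection{Proof of Theorem \ref{conformal}}

\begin{proof}
Part ii) follows from Proposition \ref{insens} and the tightness in Theorem \ref{exponent}.

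For i), let $Q:=[0,k]\times[0,1]$ with $k\ge2$ an integer. Let $Q'$ be its image under the conformal map $z\mapsto e^{\pi z/2}$. It is a quarter of an annulus, and its marked arcs are the circular ones. By Lemma \ref{arms} ii), there is $\beta>0$ such that
\[
\P\big(T(f,RQ')>0\big)\le Ce^{-\beta k}\qquad\text{for all }R\ge1.
\]

By Theorem \ref{exponent}, we can choose $M$ such that $\{f>-MR^{-h}\}$ crosses a $2R\times R$ rectangle lengthwise with probability at least $e^{-\beta/8}$, for all $R\ge1$. The same bound then holds for squares of side $R$. Fewer than $2k$ such crossings glue to a crossing of $RQ$. By Lemma \ref{fkg},
\[
\P\big(T(f,RQ)>-MR^{-h}\big)\ge e^{-\beta k/4}.
\]
Use (\ref{shift}) on $[-kR,kR]^2$. Adding $s=Mk^h/\sigma$ to $Z$ raises $f$ by $MR^{-h}$, so (\ref{cm}) gives
\[
\P\big(T(f,RQ)>0\big)\ge\exp\big(-\beta k/2-M^2k^{2h}/\sigma^2\big).
\]
Since $2h<1$, this exceeds $2Ce^{-\beta k}$ when $k$ is large. Fixing such a $k$ proves i).
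\end{proof}

The last estimate is close in spirit to the sub-exponential decay of subcritical connection probabilities found in \cite{MSev}.

\subsection{Final remarks and generalizations}

Several questions remain open. Theorem \ref{main} concerns the joint law of crossings along all large scales. For $h_0\le h<3/4$ it does not exclude Bernoulli behavior along a subsequence, and it does not decide Cardy's formula or the law of a single interface. The constant $h_0$ comes from box-crossing estimates and is small, so Theorems \ref{exponent} and \ref{conformal} do not reach the turbulent value $2/3$. We prove nothing about universality for $h\ge3/4$. The Gaussian component of $L$ is used in (\ref{shift}) and (\ref{russo}), and pure jump bases would need a substitute for both.

For modeling, the conclusion is that independent superposition of eddies, in the form (\ref{field}), cannot give both Kolmogorov scaling and percolation geometry. The last example of Section 3.3 shows that a field with the same decay of correlations can have this geometry. In that example the long-range part changes the amplitude of the vorticity and leaves its sign alone. Within ambit stochastics, this points to volatility fields that depend on the driving basis.

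\section*{Appendix A}

We state the results from percolation theory that are used in the proofs.

\begin{theorem}[Arm estimates \cite{SW,Kesten,Nolin}]\label{armthm}
Let $j\ge2$ and fix a cyclic sequence of $j$ signs, not all equal. Consider the $\Phex$-probability that $j$ disjoint lattice paths with these signs cross $\{r\le|p|\le Kr\}$. Its lower and upper limits as $r\to\infty$ are $K^{-(j^2-1)/12+o(1)}$ as $K\to\infty$. Now require in addition that the paths land on prescribed disjoint segments of the two boundaries, and continue through disjoint corridors attached there. If these segments and corridors have a fixed shape relative to the corresponding boundary, the probability changes by at most a constant factor.
\end{theorem}

The exponents are due to Smirnov and Werner. The last statement is Kesten's separation and extension of arms; see \cite[Section 4]{Nolin}.

\begin{theorem}[Box crossings \cite{KST}]\label{KST}
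For every $k\ge1$ there is an increasing homeomorphism $\psi_k$ of $[0,1]$ with the following property. Consider any positively associated bond percolation on $\mathbb Z^2$ that is invariant under the symmetries of the lattice. If $[-kn,kn]\times[-n,n]$ is crossed in the short direction with probability $p$, then it is crossed in the long direction with probability at least $\psi_k(p)$.
\end{theorem}

\begin{theorem}[OSSS inequality \cite{OSSS}; see also \cite{DM}]\label{OSSS}
Let an event $E$ depend on finitely many independent random elements. Suppose that a randomized algorithm determines $E$ by querying them one at a time, and that it queries the $i$-th with probability $\delta_i$. Let the influence $\mathrm{Inf}_i$ be the probability that resampling the $i$-th element changes $\mathbf 1_E$. Then $\operatorname{Var}(\mathbf 1_E)\le\sum_i\delta_i\,\mathrm{Inf}_i$.
\end{theorem}

\section*{Appendix B}

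The sets $U_k$ are not simply connected, so crossing them is not a quad event. This appendix reduces the matter to finitely many quads.

\begin{proof}[Proof of Lemma \ref{quads}]
Rescale the tiling by $1/r$. By Theorem \ref{armthm} with $j=4$, for large $K$ the following event has lower limiting probability at least $2K^{-5/4-\varepsilon}$: for each $k$, a simple lattice path $\gamma_k$ of sign $(-1)^k$ joins the ends of $U_k$ inside $U_k$. Read indices modulo four. Since the signs alternate, these paths are disjoint, and $\gamma_{k-1}\cup\gamma_{k+1}$ separates $\gamma_k$ from $\gamma_{k+2}$ in $\bigcup_iU_i$.

Let $\delta$ be the reciprocal of a large integer. Suppose that $\gamma_k$ comes within distance $4\delta$ of $\gamma_{k+2}\cap\mathcal A$. Then one of $\gamma_{k\pm1}$ passes between them, so three of the paths meet a square of side $C\delta$ centered in $\mathcal A$. Each of them continues in both directions to distance at least one. This gives six disjoint arms, not all of the same sign. By Theorem \ref{armthm} with $j=6$ and a union bound, the upper limiting probability that this happens anywhere is at most $C_K\delta^{-2}\delta^{35/12+o(1)}$. Fix $\delta$ so that this is below $K^{-5/4-\varepsilon}$.

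Consider the simple paths of the grid $\delta\mathbb Z^2$ that join $\Theta^{k+2}(\{8\}\times[-1,1])$ to $\Theta^{k+2}(\{K\}\times[-\frac K2,\frac K2])$ and otherwise lie in the interior of $\mathcal A$. Removing from $U_k$ the open $\delta/4$-neighborhood of such a path, in the maximum norm, leaves a polygonal Jordan domain. Mark the ends of $U_k$ on its boundary, and let $\mathcal Q_k$ be the finite family of quads obtained in this way.

One of these grid paths stays within distance $3\delta$ of $\gamma_{k+2}\cap\mathcal A$. Outside the six-arm event, $\gamma_k$ avoids its neighborhood, and therefore crosses a quad in $\mathcal Q_k$.
\end{proof}

\end{document}
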